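# Realising perfect derived categories of Tamari lattices as Fukaya–Seidel categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Fukaya–Seidel category of every isolated singularity defined by a homogeneous invariant on the quotient of the reflection representation of a symmetric group. It is the perfect derived category of a corner of a higher Auslander algebra of type $\mathbb A$, of a rational Tamari lattice, and of a lattice of rational Dyck paths. This proves a conjecture of Chapoton for the Catalan family. We also prove his conjecture for Cambrian lattices of type $B$.

## 1 Introduction

### 1.1 Main results

Give the elementary symmetric function $e_i$ weight $i$, and let $f_{n,d}$ be the power sum $x_1^{n+1}+\dots+x_d^{n+1}$, written in $e_1,\dots,e_d$. Di Dedda proved that its Fukaya–Seidel category $\mathcal F(f_{n,d})$ is the perfect derived category of the higher Auslander algebra $A_{n,d}$, first for $d=2$ [DD1] and then for all $d$ [DD2].

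After substituting $x_i^2$ for $x_i$, these singularities are invariants of the Weyl group of type $B_d$. We treat type $A_{d-1}$, that is, polynomials $g$ of weight $n+1$ in $e_2,\dots,e_d$. If $g$ has an isolated critical point, then $f_{n,d}$ deforms to $e_1^{n+1}+g$, so $g$ is a Thom–Sebastiani summand of Di Dedda's singularity. Its domain is no longer a symmetric product.

We write $d$-element subsets of $\{1,\dots,n\}$ increasingly and order them componentwise. Such a subset $Z=\{z_1<\dots<z_d\}$ determines three objects.

* The algebra $A_Z$ is the corner $eA_{n,d}e$ on the vertices $I\le Z$.
* The poset $\mathrm{Dyck}(Z)=\{I: I\le Z\}$ is the lattice of paths weakly above the path $\nu$ whose north steps are in positions $Z$.
* The poset $\mathrm{Tam}(Z)$ consists of the tuples $(\ell_1,\dots,\ell_d)$ with $\ell_j\in\{0,\dots,z_j-1\}\setminus Z$ such that any two intervals $[\ell_j,z_j]$ are nested or disjoint, ordered componentwise. This is the $\nu$-Tamari lattice of [PV], in the model of [CPS]: $[\ell_j,z_j]$ is the longest arc at $z_j$ of a non-crossing alternating tree.

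**Theorem 1.1** (Lemma 2.1, Theorems 3.3 and 3.5). *Let $2\le d<n$. A polynomial $g$ of weight $n+1$ in $e_2,\dots,e_d$ with an isolated critical point exists if and only if $\gcd(n,d)=1$. For every such $g$ there are quasi-equivalences*
$$\mathcal F(g)\simeq \mathbf{perf}(A_Z)\simeq\mathbf{perf}(\mathrm{Tam}(Z))\simeq \mathbf{perf}(\mathrm{Dyck}(Z)),\qquad z_j=1+\Big\lfloor \frac{(j-1)n}{d}\Big\rfloor .$$

For this $Z$ the two posets are the rational Tamari and Dyck lattices. The classical ones occur for $n=2d+1$. The algebraic part of the statement holds more generally.

**Theorem 1.2** (Theorem 3.5). *For every $Z$, we have $\mathbf{perf}(\mathrm{Tam}(Z))\simeq\mathbf{perf}(A_Z)\simeq\mathbf{perf}(\mathrm{Dyck}(Z))$.*

The second equivalence in Theorem 1.2 is due to Pan [Pan, Theorem 1.2], and to Gottesman [Got] for rectangles. We prove the first.

**Theorem 1.3** (Theorem 3.9). *If $T^B_d$ is the Tamari lattice of type $B_d$, then $\mathcal F(f_{2d,d})\simeq\mathbf{perf}(T^B_d)$.*

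Cambrian lattices of the same Dynkin type are derived equivalent [Lad], [Gog]. We therefore obtain the following.

**Corollary 1.4.** *Let $W$ be a Weyl group of type $A$ or $B$ with Coxeter number $h$. Let $g$ be an isolated singularity of weight $2h+2$ in the basic invariants of $W$. Then $\mathcal F(g)\simeq\mathbf{perf}(C)$ for every Cambrian lattice $C$ of $W$.*

These realisations of Tamari, Dyck and Cambrian lattices were conjectured by Chapoton [Cha, Section 4]. He observed that the Catalan weights do not in general admit invertible polynomials, so mirror symmetry for those polynomials does not cover them. The predicted fractional Calabi–Yau property was proved for Tamari lattices in [Rog] and for Cambrian lattices in [Kle]. A proof that the classical Tamari and Dyck lattices are derived equivalent is announced in [Cha] as joint work with Ladkani, which we have not seen.

The closest earlier results are those of Xing and Pan. For coprime $n,d$ and the $Z$ of Theorem 1.1, Xing [Xin] decomposed $\mathbf{perf}(A_{n,d})$ into $n$ Serre translates of $\mathbf{perf}(A_Z)$. Pan [Pan] proved that $A_{n,d}$ is derived equivalent to $A_{n,1}\otimes A_Z$, and realised $\mathbf{perf}(A_Z)$ as a subcategory of $\mathcal F(f_{n,d})$. This does not determine $\mathcal F(g)$: even with a Thom–Sebastiani theorem, one would have to cancel the factor $A_{n,1}$.

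Our proof compares two decompositions instead. A cyclically symmetric Morsification decomposes $\mathcal F(f_{n,d})$ into $n$ copies of $\mathcal F(g)$, in the spirit of Gabrielov's method [Gab]. Its vanishing paths point in the directions that minimise a certain energy. We deform this energy until the minimisers are indexed by Dyck paths, and show that the blocks keep their equivalence class throughout. The final decomposition is analogous to Fonarev's for Grassmannians [Fon].

### 1.2 Background

We work over a field $\mathbf k$ of characteristic different from $2$. Objects are considered up to shift, and $\mathrm{Hom}$ includes all degrees. Modules are covariant functors, so morphisms between projectives run against the arrows.

#### 1.2.1 Fukaya–Seidel categories

Let $f$ be weighted homogeneous with an isolated critical point. Let $F$ be obtained by adding terms of lower weight, and suppose its critical points are nondegenerate. We draw vanishing paths as running to infinity, order them counter-clockwise, and continue them along a large circle to a base point. We use two standard facts.

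**(S1)** A distinguished system of paths gives a full exceptional collection of thimbles in $\mathcal F(f)$, on which Hurwitz moves act by mutations. The collection is unchanged when $F$ and the paths are deformed together, provided the critical point of $f$ stays isolated. Critical points with equal values have disjoint vanishing cycles, hence orthogonal thimbles. See [Sei1, Sections 16–18] and [Kea1, Section 2].

**(S2)** Suppose $F$ is close to a polynomial having a critical point with germ $y^2+g$. The nearby critical points of $F$, with paths that leave together, generate a subcategory quasi-equivalent to $\mathcal F(g)$. Indeed, the local Milnor fibre embeds exactly [Kea2, Lemma 9.9], holomorphic polygons do not leave it [Sei1, Lemma 7.5], and adding a square preserves the category [Sei2].

#### 1.2.2 Symmetric products of disks

Let $\mathcal W$ be the partially wrapped Fukaya category of $\mathrm{Sym}^d(\mathbb D)$ with $n+1$ stops. We regard the boundary components between the stops as the vertices $0,\dots,n$ of a polygon, labelled counter-clockwise. A collection $\mathsf F$ of $d$ non-crossing chords defines an object $L(\mathsf F)$.

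For a chord $\alpha=[a,b]$ with $a<b$, put $\bar\alpha=\{a+1,\dots,b\}$. Write $\alpha\to\beta$ if exactly one endpoint of $\beta$ lies in $\bar\alpha$. Equivalently, a small counter-clockwise push of $\alpha$ crosses $\beta$. A *matching* from $\mathsf F$ to $\mathsf F'$ is a bijection $\sigma$ with $\alpha\to\sigma(\alpha)$ for all $\alpha\in\mathsf F$. The following facts are from [Aur] and, for general coefficients, [DJL].

**(W1)** $\mathrm{Hom}(L(\mathsf F),L(\mathsf F'))$ is the cohomology of a complex whose basis is the set of matchings. These are the intersection points of the wrapped product Lagrangians.

**(W2)** Let $\alpha,\beta,\gamma$ be the sides of a triangle, none crossed by the $d-1$ chords of $\mathsf G$. Then $L(\mathsf G\cup\alpha)$, $L(\mathsf G\cup\beta)$ and $L(\mathsf G\cup\gamma)$ form an exact triangle, in some order. An object with a repeated chord is zero. Hence $L(\mathsf G\cup\alpha)\cong L(\mathsf G\cup\gamma)$ if $\beta\in\mathsf G$; we call this a *slide*. See [Aur, Lemma 5.2].

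**(W3)** Up to shift, the Serre functor $S$ is rotation by one vertex, and $S^{n+1}$ is the identity [DJL, Proposition 2.5.1].

**(W4)** The objects $X_I=L(\{[0,i]:i\in I\})$ are the indecomposable projectives under a quasi-equivalence $\mathcal W\simeq\mathbf{perf}(A_{n,d})$ [DJL, Theorem 2.2.3].

### 1.3 Further directions

Chapoton's conjecture concerns the Cambrian lattices of all finite Coxeter groups. We do not prove it in type $D$ or in the exceptional types. In type $D$ the quotient is a branched double cover of $\mathrm{Sym}^d(\mathbb C)$, and a first step would be to establish (W1) and (W2) there.

### 1.4 Structure of the paper

Section 2 identifies $\mathcal F(g)$ with an explicit subcategory of $\mathcal W$. Section 3 constructs the tilting objects that complete the three proofs.

## 2 The Fukaya–Seidel category $\mathcal F(g)$

### 2.1 A Morsification with cyclic symmetry

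**Lemma 2.1.** *For $2\le d<n$, some polynomial $g$ of weight $n+1$ in $e_2,\dots,e_d$ has an isolated critical point if and only if $\gcd(n,d)=1$. Its Milnor number is then $m=\frac1n\binom nd$.*

*Proof.* Suppose $\delta=\gcd(n,d)>1$. Consider the subspace, of dimension $d/\delta$, on which $e_i=0$ whenever $\delta\nmid i$. There $\partial g/\partial e_i$ vanishes identically unless $i\equiv1\pmod\delta$. This leaves only $d/\delta-1$ equations, so the critical point is not isolated.

Suppose $\delta=1$. We use the potential that appears in [GORS]. Put $P=x^d+e_2x^{d-2}+\dots+e_d$, and let $g$ be the coefficient of $x^{-1}$ in the expansion of $P^{n/d}$ at infinity. At a critical point, the coefficients of $x^{-1},\dots,x^{1-d}$ in $P^{(n-d)/d}$ vanish. Thus $P^{(n-d)/d}=Q+O(x^{-d})$ for a monic polynomial $Q$.

The polynomial $(n-d)P'Q-dPQ'$ is then $O(x^{-1})$, hence zero. So $Q^d=P^{n-d}$, and coprimality forces $P=x^d$. The Milnor number is $\prod_{i=2}^d(n+1-i)/i=m$. ∎

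For the rest of this section, fix such a $g$ and put $\zeta=e^{2\pi i/n}$. For $f$ of weight $n+1$ in $e_1,\dots,e_d$, define
$$F_f=\frac{(n+1)e_1-f}{n}.$$
The substitution $e_i\mapsto\zeta^ie_i$ multiplies $F_f$ by $\zeta$.

**Lemma 2.2.** *Let $U$ be the set of those $f$ with an isolated critical point for which $F_f$ has $nm$ distinct nonzero critical values. Then $U$ is dense and connected.*

*Proof.* The set is Zariski open, so it suffices to find one element. Choose small $\varepsilon_i$ such that $g+\sum_{i\ge2}\varepsilon_ie_i$ has $m$ distinct critical values $\gamma$. Take
$$f=e_1^{n+1}+g+\sum_{i\ge2}\varepsilon_ie_1^{n+1-i}e_i.$$
By Euler's identity, the solutions of $e_1^n=(1+\gamma)^{-1}$ give critical points of $F_f$ with value $e_1$. There are $nm$ of these values, which is the Milnor number of $f$. ∎

### 2.2 The thimbles of $f_{n,d}$

Let $w$ be a polynomial of degree $n+1$ with $n$ distinct critical values $v_k$. The function $\sum_iw(x_i)$ on $\mathrm{Sym}^d(\mathbb C)$ has one nondegenerate critical point for each set $K$ of $d$ critical points of $w$. Its value there is $v_K=\sum_{k\in K}v_k$.

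For a direction $\theta\in\mathbb R$, call $\mathrm{Im}(e^{-i\theta}v)$ the *height* of $v$. If the $v_k$ have distinct heights, the thimble of $w$ over the ray $v_k+\mathbb R_{\ge0}e^{i\theta}$ is a curve joining two of $n+1$ asymptotic directions. We record it as a chord $\alpha_k(\theta)$, labelling the directions continuously in $\theta$. These chords form a non-crossing tree and have two further properties.

**(a)** When the ray from $v_i$ sweeps across $v_j$, the endpoints of $\alpha_i$ are acted on by the transposition of the endpoints of $\alpha_j$. This is the monodromy of $w$ around $v_j$.

**(b)** If $0<\theta'-\theta<2\pi$ and $\alpha_{k'}(\theta')\to\alpha_k(\theta)$, then the corresponding rays meet. Indeed, the asymptotic directions for $\theta'$ are a fraction of a step counter-clockwise from those for $\theta$, so the two curves cross. Letting $\theta'$ tend to $\theta$, we see that an arrow $\alpha_{k'}(\theta)\to\alpha_k(\theta)$ with $k'\ne k$ strictly increases height.

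**Proposition 2.3.** *There is a quasi-equivalence $\mathcal F(f_{n,d})\simeq\mathcal W$ which, for all generic $\theta\in\mathbb R$, sends the thimble over $v_K+\mathbb R_{\ge0}e^{i\theta}$ to $L(\{\alpha_k(\theta):k\in K\})$.*

*Proof.* Theorems 1.2 and 1.3 of [DD2] give this for a real Morsification $w$ and a vertical direction $\theta$. In that case the chords form a zigzag, and both collections have the endomorphism algebra denoted there by $B_{n,d}$. We propagate the statement along a generic path of pairs $(w,\theta)$, first to a small perturbation of the given $w$ and then in $\theta$ alone.

The $v_k$ are local coordinates on the space of polynomials with fixed two leading coefficients. So at each exceptional moment of the path, the pairs $K,K'$ of equal height all have the same difference of indicator functions, up to sign. These pairs are disjoint, and each undergoes a Hurwitz move.

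Suppose $|K\setminus K'|\ge2$. The heights of the $v_k$ stay distinct, so the tree does not change. By (b), there is no matching in either direction between the objects for $K$ and $K'$. The mutation is therefore trivial.

Otherwise, the ray from some $v_i$ sweeps across some $v_j$. The pairs are then $K$ and $K'=(K\setminus\{i\})\cup\{j\}$, with $i\in K$ and $j\notin K$. By (b), a matching between them must fix all chords other than $\alpha_i,\alpha_j$. If these two chords share no endpoint, nothing changes on either side.

If they share an endpoint, there is exactly one matching, and the mutation replaces the object for $K$ by the cone of the corresponding morphism. By (W2), this replaces $\alpha_i$ by the third side of the triangle, as (a) requires. (The morphism in (W2) is nonzero because the third object is exceptional.) Finally, for sets containing both $i$ and $j$, the thimble is unchanged and the chords change by a slide. ∎

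We now take $w=((n+1)x-x^{n+1})/n$, a Morsification also considered in [DJL]. Then $\sum w(x_i)=F_{f_{n,d}}$, and $v_k=\zeta^k$ for $k\in\mathbb Z/n$. Two of the $v_k$ can have equal heights only at the *walls*
$$\phi_j=\frac\pi2+\frac{\pi j}n,\qquad j\in\mathbb Z.$$
The interval $(\phi_{c-1},\phi_c)$ is *chamber* $c$. We write $\alpha_k(c)$ for the chords in this chamber, and $L_K(c)=L(\{\alpha_k(c):k\in K\})$.

**Lemma 2.4.** *We have $L_{K+1}(c+2)=SL_K(c)$, and $\alpha_k(0)=[\min(k,n-k),\,k+1]$ for $0\le k<n$.*

*Proof.* Give the asymptotic direction $\arg x=(\theta+(2j-1)\pi)/(n+1)$ the label $j$. The symmetry $w(\zeta x)=\zeta w(x)$ increases $k$ by $1$, $\theta$ by $2\pi/n$, and each label by $1$. With (W3), this proves the first claim.

For $k=0$ and $\theta=0$, the thimble is the curve
$$x=re^{i\psi},\qquad r^n=\frac{(n+1)\sin\psi}{\sin (n+1)\psi},\qquad|\psi|<\frac\pi{n+1},$$
which gives the chord $[0,1]$. By symmetry and (a), $\alpha_k(\theta)=[k,k+1]$ whenever $|\theta-2\pi k/n|\le\pi/2$.

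As $\theta$ decreases further, the ray from $\zeta^k$ crosses $\zeta^{k-s}$ at the wall $\phi_{2k-n-s}$, for $s=1,2,\dots$. At that wall $\alpha_{k-s}=[k-s,k-s+1]$. So after $s$ crossings $\alpha_k=[k-s,k+1]$. Reaching chamber $0$ takes $\max(0,2k-n)$ crossings. ∎

### 2.3 Helices

**Definition 2.5.** A *helix* is a sequence $(G_i)_{i\in\mathbb Z}$ in $\mathcal W$ with $G_{i+m}=SG_i$, in which any $nm$ consecutive terms form a full exceptional collection. Its *core* is $\langle G_{i+1},\dots,G_{i+m}\rangle$. A *mutation* of a helix mutates one adjacent pair together with all its translates by multiples of $m$; we allow this only if $m\geq2$.

By (W3), $G_{i+nm}=S^{-1}G_i$. A decomposition $\mathcal W=\langle G,\mathcal B\rangle$ always gives $\mathcal W=\langle\mathcal B,S^{-1}G\rangle$. It therefore suffices to check one window of length $nm$, and mutations take helices to helices.

**Lemma 2.6.** *Up to quasi-equivalence, the core is independent of $i$ and invariant under mutation.*

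*Proof.* Put $G=G_1$ and $\mathcal B=\langle G_2,\dots,G_m\rangle$. We compare $\langle G,\mathcal B\rangle$ with $\langle\mathcal B,SG\rangle$. Write the first as $\langle\mathcal B,G'\rangle$, with an exact triangle $G'\to G\to B_0$ and $B_0\in\mathcal B$. As modules in $B\in\mathcal B$,
$$\hom(B,G')\simeq\hom(B,B_0[-1]),\qquad \hom(B,SG)\simeq\hom(B_0,B)^\vee\simeq\hom(B,S_{\mathcal B}B_0).$$
Both categories are thus obtained by adjoining one exceptional object to $\mathcal B$, along modules which differ by the autoequivalence $S_{\mathcal B}[1]$. This proves independence of $i$. For a mutation, choose a core containing the mutated pair. ∎

**Proposition 2.7.** *There are chambers $c_K\in\mathbb Z/2n$ such that:*

1. *$c_{K+1}=c_K+2$;*
2. *the closure of $c_K$ contains $\arg v_K$ whenever $v_K\ne0$;*
3. *the objects $L_K(c)$ with $c\equiv c_K$, listed by increasing $c$ and suitably ordered within each chamber, form a helix with core $\mathcal F(g)$.*

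*Proof.* From each critical value $v\ne0$ of $F_{f_{n,d}}$, draw the ray of direction $\arg v+\varepsilon$. If $0$ is a critical value, draw from it a $\zeta$-invariant family of $n$ rays in generic directions. For small generic $\varepsilon>0$, these rays are disjoint away from $0$.

Take $f\in U$ close to $f_{n,d}$. Choose a $\zeta$-invariant distinguished system of paths for $F_f$ which avoids $0$ and follows these rays outside small disks around the old critical values. The old critical points are nondegenerate, so by (S1) the routes inside the disks do not affect the thimbles.

Continue the paths to the base point with all possible winding numbers. By Proposition 2.3 and Lemma 2.4, the resulting thimbles form a helix of the stated form. It remains to identify its core.

Move $f$ inside $U$ to a point close to $e_1^{n+1}+g$, carrying the paths along by a $\zeta$-equivariant isotopy of $\mathbb C^*$. By (S1), the helix is unchanged. Now $F_f$ is close to $w(e_1)-g/n$. This polynomial has $n$ critical points, with values $\zeta^k$ and germs equivalent to $y^2+g$. Choose a second invariant system, whose paths leave each cluster of critical values together and radially. By (S2), the $m$ thimbles from one cluster generate $\mathcal F(g)$.

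In $\mathbb C^*/\langle\zeta\rangle$, both systems become systems of $m$ disjoint arcs in an annulus. The annular braid group acts transitively on such systems. It is generated by the rotation and the half twists of cyclically adjacent arcs [KP]. The two systems therefore differ by invariant Hurwitz moves, which are mutations of helices. Lemma 2.6 completes the proof. ∎

### 2.4 Moving the vanishing paths

Let $h_k(j)=-\cos(\pi(2k-j)/n)$ be the height of $\zeta^k$ at the wall $\phi_j$. For $t\in[0,1]$ and $h\in[-1,1]$, put
$$u_t(h)=(1-t)h+t\Big(\frac1{2n}-\mathbf 1_{h=-1}\Big),\qquad H_K(j)=\sum_{k\in K}u_t(h_k(j)).$$
The function $u_t$ is strictly increasing for $t<1$, and $H_K$ sums to zero over $2n$ consecutive walls. Define a $2n$-periodic *energy* on chambers by
$$V_K(0)=0,\qquad V_K(j+1)=V_K(j)-H_K(j).$$
Let $M_t(K)$ be the set of chambers at which $V_K$ is minimal. Then $M_t(K+1)=M_t(K)+2$.

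To order the objects, give each pair $(K,c)$ a *position* $p(K,c)\in(c,c+1)$ subject to three conditions:

* $p(K+1,c+2)=p(K,c)+2$;
* two positions differ by an integer only when this rule forces it;
* for fixed $c$, a smaller height of $v_K$ at the midpoint of the chamber gives a smaller position.

**Lemma 2.8.** *Let $t<1$, $K\ne K'$, $c\in M_t(K)$ and $c'\in M_t(K')$. If $0<p(K',c')-p(K,c)<2n$, then $\mathrm{Hom}(L_{K'}(c'),L_K(c))=0$.*

*Proof.* If $c'=c$, this follows from (b) and (W1). The case $c'=c+2n$ reduces to that one by Serre duality, since $L_{K'}(c+2n)=S^{-1}L_{K'}(c)$.

Let $c<c'<c+2n$. Choose directions $\theta,\theta'$ in the two chambers with $\theta'-\theta\ne\pi$, and suppose there is a matching. By (b), it gives a bijection $k\leftrightarrow k'$ between $K$ and $K'$ such that
$$\zeta^k+se^{i\theta}=\zeta^{k'}+s'e^{i\theta'}$$
for some $s,s'\ge0$ depending on $k$. Hence
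$$h_k(j)-h_{k'}(j)=s'\sin(\theta'-\phi_j)+s\sin(\phi_j-\theta).$$
Since $K\neq K'$, we have $(s,s')\ne(0,0)$ for some $k$.

If $\theta'-\theta<\pi$, both sines are positive for $c\le j<c'$. So $H_K(j)>H_{K'}(j)$ on this range. If $\theta'-\theta>\pi$, both sines are negative for $c'\le j<c+2n$. So $H_K(j)<H_{K'}(j)$ on that complementary range. Sums over a full period vanish, so in both cases
$$V_K(c)-V_K(c')=\sum_{c\le j<c'}H_K(j)>\sum_{c\le j<c'}H_{K'}(j)=V_{K'}(c)-V_{K'}(c').$$
By minimality, the left side is at most $0$ and the right side is at least $0$. This is a contradiction, and (W1) gives the claim. ∎

A *$t$-selection* chooses a class $c_K\in M_t(K)$ modulo $2n$ for each $K$. It determines the sequence of objects $L_K(c)$ with $c\equiv c_K$, ordered by position. For $t<1$, the terms in any half-open window of length $2n$ form an exceptional collection, by Lemma 2.8. We call the selection *full* if they generate $\mathcal W$, and *equivariant* if $c_{K+1}=c_K+2$.

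Since $\gcd(n,d)=1$, the group $\mathbb Z/n$ acts freely on the sets $K$. So equivariant selections exist. A full equivariant selection is a helix.

**Proposition 2.9.** *Fix $t<1$. If one $t$-selection is full, then all are, and any two equivariant ones are related by mutations of helices.*

*Proof.* First change a single choice in a full selection, from $(K,c)$ at position $x$ to $(K,c')$ at position $x'\in(x,x+2n)$. Mutate $L_K(c)$ to the right through the terms with positions in $(x,x')$. The result is a full exceptional collection which agrees with that of the new selection except possibly in one place. The other terms determine the object in that place by semi-orthogonality. Hence:

$(*)$ $L_K(c')$ is the right mutation of $L_K(c)$ through the terms with positions in $(x,x')$.

In particular the new selection is full. This proves the first claim.

For the second, it suffices to consider two equivariant selections that differ on one orbit. Represent the two choices by $(K,c)$ and $(K,c')$, at positions $x$ and $x+\delta$. Since the action is free, $\delta$ is not an integer. After choosing lifts and possibly exchanging the selections, we may assume $0<\delta<n$.

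In the first selection, switch each $K+j$ with $0<2j<\delta$ to its second choice. Its position becomes $x+\delta+2j$, which lies in $(x+\delta,x+2n)$. In this mixed selection, every term with position in $(x,x+\delta)$ belongs to another orbit. Applying $(*)$ to it shows that $L_K(c')$ is the right mutation of $L_K(c)$ through the terms of the other orbits alone.

Now slide the whole orbit forward by $\delta$ in the first helix, mutating each time it passes another orbit. By the preceding paragraph and $S$-equivariance, the result is the second helix. ∎

**Theorem 2.10.** *$\mathcal F(g)$ is quasi-equivalent to the subcategory of $\mathcal W$ generated by the objects $L_K(0)$, where $K=\{k_1<\dots<k_d\}\subset\{0,\dots,n-1\}$ satisfies $k_j\le(j-1)n/d$ for all $j$.*

*Proof.* For $t=0$ we have $H_K(j)=|v_K|\sin(\arg v_K-\phi_j)$. Thus the chambers of Proposition 2.7 form a full equivariant $0$-selection. Reordering that helix by position only interchanges orthogonal objects, so its core is still $\mathcal F(g)$.

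For $s$ close to $t$ we have $M_s(K)\subset M_t(K)$, so every $s$-selection is a $t$-selection. By Proposition 2.9 and Lemma 2.6, the following property is therefore locally constant on $[0,1)$: the equivariant $t$-selections are helices with core $\mathcal F(g)$. It holds at $0$, hence for all $t<1$.

At $t=1$ and for $0\le c\le2n$,
$$V_K(c)=\#\{k\in K:2k<c\}-\frac{dc}{2n}.$$
A minimum can occur only at a chamber $c\equiv2k_j$, where the value is $j-1-dk_j/n$. These values are distinct because $\gcd(n,d)=1$. So the minimiser is unique modulo $2n$ and even. It is $0$ exactly when $k_j\le(j-1)n/d$ for all $j$.

The same holds for $t$ close to $1$. For such $t$, the terms in chambers $0$ and $1$ generate a core, and they are the objects in the statement. ∎

## 3 The derived equivalences

### 3.1 The derived equivalence $\mathcal F(g)\simeq\mathbf{perf}(A_Z)$

In this section $n$, $d$ and $Z$ are arbitrary unless stated otherwise. For $1\le i\le n$, call the chord $[i-1,i]$ *edge $i$*. Let $E_I$ be the object formed by the edges in $I$, and put
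$$\mathcal W_Z=\langle E_I:I\le Z\rangle.$$
Let $\mathsf F$ consist of distinct non-crossing chords. For $\alpha\in\mathsf F$, let $R_\alpha$ be the set of edges contained in the interval $\alpha$ but in no shorter chord of $\mathsf F$ nested in $\alpha$. These sets are pairwise disjoint.

**Lemma 3.1.** *$L(\mathsf F)$ is an iterated extension of objects $E_J$, with one factor for each way of choosing an edge from every $R_\alpha$.*

*Proof.* Choose a chord $\alpha$ which is not an edge and is maximal under inclusion. The face directly beneath it is a polygon. Its other sides are the edges in $R_\alpha$ and some chords of $\mathsf F$.

Triangulate this face and apply (W2). This exhibits $L(\mathsf F)$ as an iterated extension of the objects obtained by replacing $\alpha$ with one of the other sides. Replacing it with a chord of $\mathsf F$ gives zero. Replacing it with an edge of $R_\alpha$ leaves the other sets $R_\beta$ unchanged. Induct on the number of chords that are not edges. ∎

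Call $\mathsf F$ *$Z$-admissible* if, for each $j$, at least $j$ of its chords lie in $[0,z_j]$.

**Corollary 3.2.**

1. *If $\mathsf F$ is $Z$-admissible, every factor $E_J$ has $J\le Z$. In particular $L(\mathsf F)\in\mathcal W_Z$.*
2. *If the right endpoints of $\mathsf F$ are distinct and form the set $I$, then $E_I$ occurs once and all other factors have $J<I$.*
3. *If the left endpoints are distinct and form the set $I-1$, then $E_I$ occurs once and all other factors have $J>I$.*

*Proof.* The first statement is immediate. In the other two, the last (respectively first) edge of each chord $\alpha$ belongs to $R_\alpha$. ∎

**Theorem 3.3.** *For every $Z$, we have $\mathcal W_Z\simeq\mathbf{perf}(A_Z)$. For $g$ and $Z$ as in Theorem 1.1, we have $\mathcal F(g)\simeq\mathcal W_Z$.*

*Proof.* For each $I\le Z$, take any non-crossing collection with right endpoints $I$. By Corollary 3.2(2) and induction on $I$, these objects generate $\mathcal W_Z$. Applied to the $X_I$, this gives the first claim by (W4). By Lemma 2.4, it also applies to the generators in Theorem 2.10, which gives the second. ∎

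### 3.2 A tilting object for the Tamari lattice

**Lemma 3.4.** *Let $\mathcal P$ be a finite poset and $Z$ a set of $d$ vertices. For $x\in\mathcal P$, let $\mathsf T_x$ be a non-crossing collection with one chord from each $z\in Z$ to a vertex outside $Z$. Assume that:*

1. *there is exactly one matching from $\mathsf T_x$ to $\mathsf T_y$ if $x\le y$, and none otherwise;*
2. *if $y$ covers $x$, then $\mathsf T_x$ and $\mathsf T_y$ differ in one chord.*

*Then, after shifts, the objects $L(\mathsf T_x)$ span a category concentrated in degree $0$ and isomorphic to the incidence category of $\mathcal P$.*

*Proof.* Let $Y$ be the object formed by the chords joining $z$ to $z+1$ (modulo $n+1$), for $z\in Z$. A chord has an arrow to the one joining $z$ and $z+1$ exactly when it has $z$ as an endpoint. So each $\mathrm{Hom}(L(\mathsf T_x),Y)$ is one-dimensional. Shift $L(\mathsf T_x)$ so that a generator $q_x$ has degree $0$.

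Suppose $y$ covers $x$, and that the collections differ at $z$. The two chords at $z$ span a triangle which the remaining chords do not cross. The third object in (W2) has no chord ending at $z$, so it has no morphisms to $Y$. The morphism between $L(\mathsf T_x)$ and $L(\mathsf T_y)$ therefore induces an isomorphism on $\mathrm{Hom}(-,Y)$. By assumption 1, it goes from $x$ to $y$.

Composing along chains, we find that for all $x\le y$ the one-dimensional morphism space has a unique generator $f_{yx}$ with $q_yf_{yx}=q_x$. It has degree $0$, and uniqueness gives $f_{x''x'}f_{x'x}=f_{x''x}$. Higher products vanish for degree reasons. ∎

For $\ell\in\mathrm{Tam}(Z)$, let $\mathsf T_\ell$ consist of the chords $\alpha_j=[\ell_j,z_j]$.

**Theorem 3.5.** *After shifts, the $L(\mathsf T_\ell)$ are the indecomposable projectives under a quasi-equivalence $\mathcal W_Z\simeq\mathbf{perf}(\mathrm{Tam}(Z))$.*

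*Proof.* We check the hypotheses of Lemma 3.4 for the reversed order, and then prove generation.

*Matchings.* Write $\alpha'_j=[\ell'_j,z_j]$. Then $\alpha_j\to\alpha'_j$ exactly when $\ell'_j\le\ell_j$. So it suffices to show that every matching from $\mathsf T_\ell$ to $\mathsf T_{\ell'}$ pairs $\alpha_j$ with $\alpha'_j$ for all $j$. Assume this for the indices below $j$.

Each $\bar\alpha_i$ with $i\ge j$ either contains $\bar\alpha_j$ or is disjoint from it. If $\ell'_j>\ell_j$, both endpoints of $\alpha'_j$ lie in $\bar\alpha_j$, and $\alpha'_j$ cannot be matched. Hence $\ell'_j\le\ell_j$. No $\alpha'_i$ with $i>j$ then has an endpoint in $\bar\alpha_j$, so $\alpha_j$ is paired with $\alpha'_j$.

*Covers.* Suppose $\ell<\ell'$, and let $j$ be the first index at which they differ. Replacing $\ell_j$ by $\ell'_j$ gives an element of $\mathrm{Tam}(Z)$ above $\ell$ and weakly below $\ell'$. So a cover changes only one entry.

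*Generation.* Each $\mathsf T_\ell$ is $Z$-admissible, so its object lies in $\mathcal W_Z$. Conversely, let $I\le Z$. For $j=1,\dots,d$ in turn, let $x_j$ be the largest unused element of $I-1$ that is less than $z_j$. It exists because $I\le Z$.

The chords $[x_j,z_j]$ do not cross, and they have distinct left endpoints and distinct right endpoints. They therefore form disjoint increasing paths, each starting outside $Z$. Slides replace each path by the chords joining its first vertex to its other vertices. This gives some $\mathsf T_\ell$.

By Corollary 3.2(1) and (3), the object $L(\mathsf T_\ell)$ has $E_I$ as a factor once, and its other factors satisfy $I<J\le Z$. Descending induction on $I$ shows that the $L(\mathsf T_\ell)$ generate $\mathcal W_Z$. ∎

Pan's theorem [Pan, Theorem 1.2] states that the lattice of partitions inside a given diagram is derived equivalent to the corresponding corner of the higher Auslander algebra. In our notation, $\mathbf{perf}(\mathrm{Dyck}(Z))\simeq\mathbf{perf}(A_Z)$. Together with Theorems 3.3 and 3.5, this proves Theorems 1.1 and 1.2.

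**Remark 3.6.** Lemma 3.1 and the generation argument use only (W2). They therefore apply inside any subpolygon, with its vertices listed in cyclic order from any starting vertex, in the presence of fixed chords that cross none of its chords.

### 3.3 The Tamari lattice of type $B$

By [Tho, Propositions 3 and 4], $T^B_d$ is the set of vectors $r\in(\{0,\dots,d-1\}\cup\{\infty\})^d$, ordered componentwise, such that:

* $r_i\le r_j-(j-i)$ whenever $i<j$ and the right side is non-negative;
* $r_{d+j-r_j}=\infty$ whenever $j\le r_j<\infty$.

A cover changes exactly one entry [Tho, Lemma 6]. Call an index $j$ *infinite* if $r_j=\infty$.

Take $n=2d$ and $z_j=2j-1$. We attach to $r$ one chord $\alpha_j$ at each $z_j$. If $r_j<j$, it is the *backward* chord $[z_j-2r_j-1,z_j]$. Otherwise it is the *forward* chord $[z_j,2k]$, with *target* $k=d+j-r_j$ if $r_j$ is finite and $k=j$ if $j$ is infinite. The conditions on $r$ become the following.

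**(B1)** If a backward chord passes over $z_i$, then $\alpha_i$ is backward and nested in it.

**(B2)** Every target is an infinite index. The finite forward indices precede all infinite ones, and their targets weakly decrease.

In particular the chords do not cross. Denote their collection by $\mathsf T_r$.

**Lemma 3.7.** *There is exactly one matching from $\mathsf T_r$ to $\mathsf T_{r'}$ if $r\le r'$, and none otherwise.*

*Proof.* We have $\alpha_j\to\alpha'_j$ exactly when $r_j\le r'_j$. So we must show that any matching pairs $\alpha_j$ with $\alpha'_j$ for all $j$. We begin with two observations.

(i) If $k$ is infinite for $r'$, then $\alpha'_k=[z_k,z_k+1]$. It can only be paired with $\alpha_k$.

(ii) Let $k$ be infinite for $r$. Let $k'$ be the first index after $k$ that is infinite for $r'$, or $d+1$ if there is none. For $k<i<k'$ we have $\bar\alpha_i\subset[2k+1,2k'-2]$. The only chords of $r'$ with an endpoint in this interval are the $\alpha'_i$ with $k<i<k'$. So these two groups are matched with each other. Since $\bar\alpha_k=\{2k\}$, the chord $\alpha_k$ must then be paired with a forward chord of target $k$. Hence $k$ is infinite for $r'$.

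Now assume the claim for the indices below $j$.

Suppose $\alpha_j$ is backward. As in Theorem 3.5, $\alpha'_j$ cannot be a shorter backward chord. By (B1), no $\alpha'_i$ with $i>j$ then has an endpoint in $\bar\alpha_j$. So $\alpha_j$ is paired with $\alpha'_j$.

Suppose $\alpha_j$ is forward, with target $k$. Every $\bar\alpha_i$ with $i\ge j$ lies to the right of $z_j$, so $\alpha'_j$ is forward too. If $j$ is infinite for $r'$, apply (i). Otherwise $j<k$ by (ii).

For $j\le i\le k$ we have $\bar\alpha_i\subset[2j,2k]$. The backward chords of $r'$ starting at $2k$ are already used in (ii). So the available partners for these $k-j+1$ chords are the $\alpha'_i$ with $j<i\le k$, and possibly $\alpha'_j$. By counting, $\alpha'_j$ must be available, so its target is at most $k$. By (B1) and (B2), each $\alpha'_i$ with $j<i\le k$ then has both endpoints in $\bar\alpha_j=[2j,2k]$. Thus $\alpha_j$ is paired with $\alpha'_j$. ∎

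**Lemma 3.8.** *The objects $L(\mathsf T_r)$ generate $\mathcal W$.*

*Proof.* Let $\mathcal A$ be the subcategory they generate. We show that $E_I\in\mathcal A$ by induction on $I$.

Regard $I$ as a binary word of length $2d$. Let $-q$ be the minimum of $|I\cap[1,2j]|-j$ over $0\le j\le d$, first attained at $j_0$. The word after position $2j_0$ factors as
$$D_0\,b_1\,D_1\cdots b_s\,D_s,\qquad b_i\in\{01,11\},$$
where the $D_i$ are Dyck words: balanced words in which every prefix has at least as many ones as zeros. To obtain this, repeatedly remove the longest Dyck prefix and then the next two letters. Exactly $q$ of the $b_i$ equal $11$.

If $s=0$, then $I$ is a Dyck word, so $I\le Z$. The vectors with no infinite index give precisely the collections of $\mathrm{Tam}(Z)$. Hence $E_I\in\mathcal A$ by Theorem 3.5.

Otherwise, let $b_i$ occupy positions $2k_i-1$ and $2k_i$, and put $k_{s+1}=d+1$. The collections $\mathsf T_r$ whose infinite indices are $k_1,\dots,k_s$ consist of the edges $2k_i$ together with an arbitrary Tamari collection on each of the following polygons:

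* the intervals $[2k_i,\,2k_{i+1}-3]$, for $1\le i\le s$;
* the polygon $\Pi$ with vertices $2k_1,\dots,2k_s,0,1,\dots,2k_1-3$, in this order.

In each polygon the odd vertices play the role of $Z$. By Remark 3.6, the object remains in $\mathcal A$ if each Tamari collection is replaced by any admissible collection.

We construct such a collection from $I$. By the choice of $j_0$ and the Dyck property of $D_0$,
$$|I\cap[1,z_j]|\ge j-q\qquad(1\le j<k_1),$$
with equality at $j_0$ if $q>0$. Take the edges of $I$. Whenever $b_i=11$, replace edge $2k_i-1$ by a chord $\gamma_i$ ending at $2k_i$. For $i\ge2$, let $\gamma_i$ start at $2k_{i-1}$. For $i=1$, let it start at the first $z_j$ at which equality holds above. Call the resulting collection $\mathsf F$.

On the interval $[2k_i,2k_{i+1}-3]$, the collection $\mathsf F$ is admissible because $D_i$ is a Dyck word. On $\Pi$, it consists of the $q$ chords $\gamma_i$ and the edges of $I$ before $b_1$; note that edge $2k_1-2$ is not in $I$. The initial segment of $\Pi$ ending at $z_j$ contains all the $\gamma_i$, except that it misses $\gamma_1$ when $z_j$ precedes its starting point. In that case the displayed inequality is strict. So this segment always contains at least $j$ chords, and $\mathsf F$ is admissible on $\Pi$.

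Therefore $L(\mathsf F)\in\mathcal A$. Sliding each $\gamma_i$ along edge $2k_i$ gives a collection with right endpoints $I$. By Corollary 3.2(2) and induction, $E_I\in\mathcal A$. ∎

**Theorem 3.9.** *There are quasi-equivalences $\mathcal F(f_{2d,d})\simeq\mathbf{perf}(A_{2d,d})\simeq\mathbf{perf}(T^B_d)$.*

*Proof.* The first is [DD2, Corollary 1.4]. Lemmas 3.4, 3.7 and 3.8 identify $\mathcal W$ with the perfect derived category of the opposite of $T^B_d$. Since $A_{2d,d}$ is isomorphic to its opposite algebra, the second follows from (W4). ∎

Corollary 1.4 now follows. In type $A_{d-1}$ we have $2h+2=2d+2$, which is Theorem 1.1 with $n=2d+1$. In type $B_d$, halving the weights gives weights $1,\dots,d$ and total weight $2d+1$. By (S1), every isolated singularity with these weights has the same category as $f_{2d,d}$.

## References

[Aur] D. Auroux, *Fukaya categories of symmetric products and bordered Heegaard-Floer homology*, J. Gökova Geom. Topol. 4 (2010).

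[Cha] F. Chapoton, *Posets and fractional Calabi–Yau categories*, arXiv:2303.11656.

[CPS] C. Ceballos, A. Padrol, C. Sarmiento, *Geometry of ν-Tamari lattices in types A and B*, arXiv:1611.09794.

[DD1] I. Di Dedda, *Realising perfect derived categories of Auslander algebras of type A as Fukaya-Seidel categories*, arXiv preprint (2022).

[DD2] I. Di Dedda, *Symplectic higher Auslander correspondence for type A*, arXiv:2311.16859.

[DJL] T. Dyckerhoff, G. Jasso, Y. Lekili, *The symplectic geometry of higher Auslander algebras: symmetric products of disks*, arXiv:1911.11719.

[Fon] A. Fonarev, *Minimal Lefschetz decompositions of the derived categories for Grassmannians*, Izv. Math. 77 (2013).

[Gab] A. Gabrielov, *Polar curves and intersection matrices of singularities*, Invent. Math. 54 (1979).

[Gog] M. Goguet, *Derived equivalence of posets of torsion classes*, arXiv:2606.21239.

[GORS] E. Gorsky, A. Oblomkov, J. Rasmussen, V. Shende, *Torus knots and the rational DAHA*, Duke Math. J. 163 (2014).

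[Got] T. Gottesman, *Fractionally Calabi-Yau lattices that tilt to higher Auslander algebras of type A*, arXiv:2406.09148.

[Kea1] A. Keating, *Lagrangian tori in four-dimensional Milnor fibres*, arXiv:1405.0744.

[Kea2] A. Keating, *Dehn twists and free subgroups of symplectic mapping class groups*, arXiv:1204.2851.

[Kle] M. Kleinau, *Cambrian lattices are fractionally Calabi-Yau via 2-cluster combinatorics*, arXiv:2603.23354.

[KP] R. Kent, D. Peifer, *A geometric and algebraic description of annular braid groups*, Internat. J. Algebra Comput. 12 (2002).

[Lad] S. Ladkani, *Universal derived equivalences of posets of cluster tilting objects*, arXiv preprint (2007).

[Pan] S. Pan, *Relative tilting, interlacing categories and rational Dyck posets*, arXiv:2608.06696.

[PV] L.-F. Préville-Ratelle, X. Viennot, *An extension of Tamari lattices*, arXiv:1406.3787.

[Rog] B. Rognerud, *The bounded derived categories of the Tamari lattices are fractionally Calabi-Yau*, arXiv:1807.08503.

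[Sei1] P. Seidel, *Fukaya categories and Picard–Lefschetz theory*, EMS, 2008.

[Sei2] P. Seidel, *Suspending Lefschetz fibrations, with an application to local mirror symmetry*, Comm. Math. Phys. 297 (2010).

[Tho] H. Thomas, *Tamari lattices and noncrossing partitions in type B and beyond*, arXiv:math/0311334.

[Xin] W. Xing, *Replicated algebras derived equivalent to higher Auslander algebras of type A*, arXiv:2511.22655.
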